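\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\allowdisplaybreaks[1]
\title[Wildness of the Anick automorphism in characteristic two]{Wildness of the Anick automorphism\\ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Put $\delta=xz-yt$. We prove that the Anick automorphism
$$
f=(x+\delta t,\ y+\delta z,\ z,\ t)
$$
of the polynomial ring $F[x,y,z,t]$ is wild over every field $F$ of characteristic $2$. In fact, neither of its first two components occurs in any tame automorphism. Together with the factorization over $\ZZ[1/2]$ found by Miasnikov and Shestakov, this shows that $f$ is tame over a commutative ring exactly when $2$ is a unit. Replacing $\delta$ by $(zt\delta)^{p-1}$ gives an automorphism that is tame in characteristic zero and wild in characteristic $p$.

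We also show that the Freudenburg--Moser-Jauslin involution is tame in characteristic $3$.
\end{abstract}

\maketitle

\section{Statement and conventions}

Let $A$ be a nonzero commutative ring. An $A$-automorphism $\varphi$ of $A[x_1,\ldots,x_n]$ is written as the tuple $(f_1,\ldots,f_n)$ of its \emph{components} $f_i=\varphi(x_i)$. The \emph{elementary} automorphisms are
$$
E(i,c,q)=(x_1,\ldots,x_{i-1},cx_i+q,x_{i+1},\ldots,x_n),
$$
with $c$ a unit of $A$ and $q$ independent of $x_i$. We abbreviate $E(i,1,q)$ to $E_{x_i}(q)$. Products of elementary and linear automorphisms are \emph{tame over $A$}, and all other automorphisms are \emph{wild}. Over a field the elementary automorphisms alone generate the tame group.

Over a field, wild automorphisms do not exist for $n\le2$, by the theorems of Jung \cite{Jung} and van der Kulk \cite{vdKulk}. For $n=3$, the Nagata automorphism was proved wild by Shestakov and Umirbaev \cite{SU} in characteristic zero, and recently by Kuroda \cite{Kuroda} in characteristic at least $7$. It becomes tame in four variables \cite{Smith}. The classical candidate for $n=4$ is Anick's automorphism
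$$
f=(x+\delta t,\ y+\delta z,\ z,\ t),\qquad \delta=xz-yt,
$$
which acts on $x,y$ by Cohn's nonelementary matrix \cite{Cohn}. Miasnikov and Shestakov \cite[Theorem~1]{MS} proved that $f$ is tame over $\ZZ[1/2]$, and left characteristic $2$ open. We show that the denominator $2$ cannot be avoided.

\begin{theorem}\label{thm:main}
The Anick automorphism $f$ is tame over $A$ if and only if $2$ is a unit of $A$. In particular, it is wild over $\ZZ$ and over every field $F$ of characteristic $2$. Over such a field, neither $x+\delta t$ nor $y+\delta z$ is a component of a tame automorphism of $F[x,y,z,t]$.
\end{theorem}

No restriction is placed on the factors: they may move all four variables.

The map $f$ is the case $h=\delta$ of the family
$$
\sigma_h=(x+ht,\ y+hz,\ z,\ t),\qquad h\in F[z,t,\delta].
$$
These maps fix $\delta$, so $\sigma_h\sigma_k=\sigma_{h+k}$. We regard $h$ as a polynomial in the three independent generators $z,t,\delta$. In characteristic $p>0$, call a monomial $z^it^j\delta^k$ \emph{critical} if $i\equiv j\equiv k\equiv-1\pmod p$.

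\begin{theorem}\label{thm:family}
Let $F$ be a field of characteristic $p\ge0$, and let $h\in F[z,t,\delta]$.
\begin{enumerate}
\item If $p>0$ and $h$ contains a critical monomial, or if $p=2$ and $\partial h/\partial\delta\ne0$, then $\sigma_h$ is wild.
\item For $0\neq c\in F[z,t]$, the map $\sigma_{c\delta}$ is tame if and only if $p\ne2$.
\item If $p=0$, then $\sigma_h$ is tame. If $p$ is odd, $F$ is infinite and $h$ lies in the ideal $(z,t)$ of $F[z,t,\delta]$, then $\sigma_h$ is tame if and only if $h$ contains no critical monomial.
\item If $p>0$, $r\geq0$ and $k=(zt\delta s_1\cdots s_r)^{p-1}$, then $(x+kt,y+kz,z,t,s_1,\ldots,s_r)$ is a wild automorphism of $F[x,y,z,t,s_1,\ldots,s_r]$.
\end{enumerate}
\end{theorem}

The proof of wildness has three steps. The Cartier operator attaches to each automorphism a derivation, its flux. A degree inequality then shows that a nonzero flux forces the partial derivatives of the automorphism to be nearly proportional. Finally, this inequality controls all cancellation in the flux of a product of elementary maps.

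The flux itself is known. For Jacobian determinant $1$, it is the Cartier image of the de Rham cocycle used by Bara\'nczuk and \'Slusarski \cite{BS}, who also point to a formal version in work of Ma. They apply it to prove that tame groups over finite fields are not finitely generated for $n\geq2$. Monomials with all exponents congruent to $-1$ appear earlier in the generators of Maubach and Willems \cite{MW}. The necessary condition for tameness in \cite{BS}, that the Cartier operator can be iterated on the flux until zero is reached, does not detect $f$: its first iterate is, up to sign, the exact form $d\delta\wedge dz\wedge dt$. The new ingredients here are Lemmas~\ref{lem:angle} and~\ref{lem:chain}. Our tame factorizations are built from Smith's commutator \cite{Smith} and the splitting of $f$ introduced in \cite{MS}.

\medskip

{\bf Theorem~\ref{thm:fmj}} concerns the second result of \cite{MS}, on the Freudenburg--Moser-Jauslin involution \cite{FMJ}. There the associated automorphism $\psi$ of $F[a,b,x,y]$ is factored over $F[b]$ in characteristic different from $2$ and $3$. We prove that such a factorization exists in characteristic $3$ and does not exist in characteristic $2$.

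\medskip

Some cases are not decided here. We do not know whether $\psi$ is tame in characteristic $2$ when the factors may move $b$. Theorem~\ref{thm:family} also omits some members of the family, for example $h=\delta^2$ in characteristics $2$ and $3$.

\medskip

As in \cite{MS}, products are defined by $(\varphi\chi)(g)=\varphi(\chi(g))$. Hence multiplying $\varphi$ on the right by $E(i,c,q)$ replaces $f_i$ by $cf_i+\varphi(q)$. We write $\deg$ for total degree, extended to fractions by $\deg(g/h)=\deg g-\deg h$, with $\deg0=-\infty$.

\section{A derivation attached to an automorphism}\label{sec:flux}

Tameness is preserved by field extension, so wildness may be proved over an algebraic closure. In Sections~\ref{sec:flux}--\ref{sec:wild}, therefore, $F$ is a perfect field of characteristic $p>0$. Let $n\ge3$, and set
\[
R=F[x_1,\ldots,x_n],\qquad K=F(x_1,\ldots,x_n),\qquad \partial_k=\partial/\partial x_k.
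\]
Every $g\in K$ is uniquely a sum $\sum_\alpha g_\alpha^px^\alpha$, with $g_\alpha\in K$ and $\alpha\in\{0,\ldots,p-1\}^n$. Define
\[
C(g)=g_{(p-1,\ldots,p-1)}.
\]
This is the Cartier operator \cite{Cartier} on forms of top degree, with $dx_1\wedge\cdots\wedge dx_n$ suppressed. It is additive, maps $R$ into $R$, and satisfies $C(h^pg)=hC(g)$.

The \emph{partial derivatives} of an automorphism $\varphi=(f_1,\ldots,f_n)$ are the commuting derivations $D_i=\partial/\partial f_i$ of $R=F[f_1,\ldots,f_n]$. We extend them to $K$. The operator $C$ and the degree always refer to $x_1,\ldots,x_n$.

\begin{lemma}\label{lem:cartier}
Let $g,q\in K$, with $D_iq=0$. Then
\begin{enumerate}
\item $p\deg C(g)\le\deg g-n(p-1)$;
\item $C(D_ig)=0$;
\item $C(qg^{p-1}D_ig)=C(qf_i^{p-1})\,D_ig$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is immediate for polynomials. The general case follows by writing $g$ with a $p$th power as denominator.

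(2) The Jacobian determinant of $\varphi$ is a nonzero constant. Up to this constant, the $D_ix_k$ are the cofactors of the $i$th row of the Jacobian matrix. Jacobi's identity for cofactors gives $\sum_k\partial_k(D_ix_k)=0$. Thus $D_ig=\sum_k\partial_k(gD_ix_k)$, and $C\partial_k=0$ by the definition of $C$.

(3) Denote the left side by $L(g)$. The polynomial $P=((X+Y)^p-X^p-Y^p)/p$ has integer coefficients, and
\[
(g+h)^{p-1}D_i(g+h)-g^{p-1}D_ig-h^{p-1}D_ih=D_iP(g,h).
\]
So $L$ is additive by (2). The identity
\[
(gh)^{p-1}D_i(gh)=h^pg^{p-1}D_ig+g^ph^{p-1}D_ih
\]
gives $L(gh)=hL(g)+gL(h)$. Hence $L$ is a derivation of $K$. It vanishes on $F$ and on every $f_j$ with $j\ne i$, so $L=L(f_i)D_i$.
\end{proof}

Define a map $\Lambda_\varphi:R\to R$, in general not additive, by
\[
\Lambda_\varphi(g)=C(f_i\,g^{p-1}D_ig).
\]

\begin{lemma}\label{lem:Lambda}
\begin{enumerate}
\item The map $\Lambda_\varphi$ does not depend on $i$, and it vanishes on each component of $\varphi$.
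\item If $e=E(i,c,q)$, then $\Lambda_{\varphi e}-\Lambda_\varphi=hD_i$ for some $h\in R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $i\ne j$ we have
\[
f_ig^{p-1}D_ig-f_jg^{p-1}D_jg
=D_j(f_if_jg^{p-1}D_ig)-D_i(f_if_jg^{p-1}D_jg),
\]
and $C$ kills the right side. To see that $\Lambda_\varphi(f_j)=0$, use an index $i\ne j$.

(2) The $i$th component of $\varphi e$ is $cf_i+\varphi(q)$, and its $i$th partial derivative is $c^{-1}D_i$. The difference of the two maps at $g$ is therefore $C(c^{-1}\varphi(q)g^{p-1}D_ig)$. Apply Lemma~\ref{lem:cartier}(3).
\end{proof}

The \emph{flux} of $\varphi$ is the derivation
\[
V_\varphi=\sum_{k=1}^n\Lambda_\varphi(x_k)\,\partial_k
\]
of $R$. By Lemma~\ref{lem:Lambda}, $V_{\id}=0$ and $V_{\varphi e}-V_\varphi\in RD_i$. For tame $\varphi$, the same lemma shows that $\Lambda_\varphi-\Lambda_{\id}$ is a derivation. Evaluating it on the $x_k$ gives
\begin{equation}\label{eq:difference}
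\Lambda_\varphi=\Lambda_{\id}+V_\varphi.
\end{equation}

\section{A degree inequality for two partial derivatives}

For derivations $a=\sum a_k\partial_k$ and $b=\sum b_k\partial_k$ of $K$, put
\[
d(a)=\max_k\deg a_k,\qquad d(a\wedge b)=\max_{k,l}\deg(a_kb_l-a_lb_k).
\]
When $a,b\ne0$, define
\[
\theta(a,b)=d(a)+d(b)-d(a\wedge b)\in[0,\infty].
\]
This number measures the cancellation in $a\wedge b$; similar quantities occur in the inequalities of Shestakov--Umirbaev type \cite{Kuroda}. It is unchanged when $a$ or $b$ is multiplied by a nonzero element of $K$. It is infinite exactly when $a$ and $b$ are proportional over $K$. We need the usual ultrametric inequality for projective distance.

\begin{lemma}\label{lem:ultra}
For nonzero $a,b,c$ we have $\theta(a,c)\ge\min\{\theta(a,b),\theta(b,c)\}$.
\end{lemma}

\begin{proof}
Rescale so that $d(a)=d(b)=d(c)=0$ and $b_k=1$ for some $k$. The coefficients of $a'=a-a_kb$ are minors of the pair $a,b$, so $d(a')\le-\theta(a,b)$. Now use $a\wedge c=a'\wedge c+a_k\,b\wedge c$.
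\end{proof}

Set
\[
\kappa=(n-1)(p-1)-1\ge1.
\]

\begin{lemma}\label{lem:angle}
Any two partial derivatives $D_i,D_j$ of an automorphism $\varphi$ satisfy
\[
\boxed{\theta(D_i,D_j)\ge p\,d(V_\varphi)+\kappa.}
\]
\end{lemma}

\begin{proof}
The case $i=j$ is trivial, so take $i=1$, $j=2$. Write $D_1=\sum a_k\partial_k$ and $D_2=\sum b_k\partial_k$. We shall replace $f_1$, in the definition of $\Lambda_\varphi$, by a rational function of controlled degree.

Choose a minor $\Delta=a_rb_s-a_sb_r$ of degree $d(D_1\wedge D_2)$. It is nonzero, since $D_1,D_2$ are independent over $K$. Put
\[
H_1=\frac{x_r(b_sD_1-a_sD_2)}{\Delta},\qquad
H_2=\frac{x_s(a_rD_2-b_rD_1)}{\Delta}.
\]
By the choice of $\Delta$, we have $d(H_1),d(H_2)\le1$. Thus neither derivation increases the degree of an element of $K$. Moreover,
\[
H_1x_r=x_r,\qquad H_1x_s=0,\qquad H_2x_r=0,\qquad H_2x_s=x_s.
\]
The space $KD_1+KD_2$ consists of all $F$-derivations of $K$ that kill $f_3,\ldots,f_n$. It is therefore closed under brackets and $p$th powers. Since $\Delta\ne0$, its elements are determined by their values on $x_r,x_s$. It follows that $H_1,H_2$ form a basis of this space, and that
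\[
H_1H_2=H_2H_1,\qquad H_1^p=H_1,\qquad H_2^p=H_2.
\]
Consequently the element
\[
\ell=(1-H_1^{p-1})(1-H_2^{p-1})f_1
\]
is killed by $H_1$ and $H_2$, and hence by $D_1$ and $D_2$. We have
\[
f_1-\ell=H_1^{p-1}f_1+(1-H_1^{p-1})H_2^{p-1}f_1,\qquad
H_1f_1=\frac{x_rb_s}\Delta,\qquad H_2f_1=-\frac{x_sb_r}\Delta.
\]
These formulas give
\begin{equation}\label{eq:small}
\deg(f_1-\ell)\le1+d(D_2)-d(D_1\wedge D_2).
\end{equation}

Since $\ell f_1^{p-1}=D_2(f_2\ell f_1^{p-1})$, parts (3) and (2) of Lemma~\ref{lem:cartier} yield
\[
C(\ell x_k^{p-1}D_1x_k)=C(\ell f_1^{p-1})D_1x_k=0.
\]
Hence $V_\varphi(x_k)=C\bigl((f_1-\ell)x_k^{p-1}a_k\bigr)$. By Lemma~\ref{lem:cartier}(1) and \eqref{eq:small},
\[
p\deg V_\varphi(x_k)\le1+d(D_2)-d(D_1\wedge D_2)+(p-1)+d(D_1)-n(p-1)
=\theta(D_1,D_2)-\kappa
\]
for every $k$.
\end{proof}

\section{The flux of a tame automorphism}

A partial derivative $D_i$ satisfies $1=D_if_i=\sum_k(D_ix_k)\partial_kf_i$, so its coefficients generate the unit ideal of $R$. Also, for a derivation $W$ of $R$,
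\begin{equation}\label{eq:primitive}
W\in KD_i\quad\Longrightarrow\quad W=W(f_i)D_i\in RD_i.
\end{equation}

Each elementary factor adds a multiple of a partial derivative to the flux. The next lemma shortens the resulting sum until its leading terms cannot cancel.

\begin{lemma}\label{lem:chain}
Let $\varphi$ be tame, with $V_\varphi\ne0$. There are pairs $(Y_1,V_1),\ldots,(Y_m,V_m)$, with $m\geq1$ and $V_m=V_\varphi$, that have the following properties, where $V_0=0$.
\begin{enumerate}
\item For each $j$, some tame automorphism has flux $V_j$ and has $Y_j$ as a partial derivative.
\item $V_j=V_{j-1}+h_jY_j$ with $h_j\in R$.
\item $d(V_j)\ge d(Y_j)$ for $1\le j\le m$.
\item $d(V_m\wedge Y_m)\le d(Y_m)-\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a sequence of pairs with $V_m=V_\varphi$ a \emph{chain} if it satisfies (1), (2) and
\begin{equation}\label{eq:chain}
\theta(Y_j,Y_{j+1})\ge p\,d(V_j)+\kappa\qquad(1\le j<m).
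\end{equation}
To obtain a chain, write $\varphi=e_1\cdots e_m$ with elementary factors, and put $\varphi_j=e_1\cdots e_j$. Let $V_j$ be the flux of $\varphi_j$, and let $Y_j$ be its partial derivative with respect to the component changed by $e_j$. Then $Y_j$ is also a scalar multiple of a partial derivative of $\varphi_{j-1}$. Lemma~\ref{lem:Lambda} gives (2), and Lemma~\ref{lem:angle}, applied to $\varphi_j$, gives \eqref{eq:chain}.

Now choose a chain of least length. It need not come from a factorization of $\varphi$.

Suppose that $V_j=V_{j-1}$. Deleting the pair $(Y_j,V_j)$ preserves (1), (2) and the last flux. A new instance of \eqref{eq:chain} arises only if $1<j<m$, and it holds by Lemma~\ref{lem:ultra}:
\[
\theta(Y_{j-1},Y_{j+1})\ge\min\{\theta(Y_{j-1},Y_j),\theta(Y_j,Y_{j+1})\}\ge p\,d(V_{j-1})+\kappa.
\]
This contradicts minimality, so every $h_j$ is nonzero.

Suppose next that $Y_j$ and $Y_{j+1}$ are proportional. Then $V_{j+1}-V_{j-1}\in RY_{j+1}$ by \eqref{eq:primitive}, and $\theta(Y_{j-1},Y_{j+1})=\theta(Y_{j-1},Y_j)$ if $j>1$. Again $(Y_j,V_j)$ can be deleted. Thus $Y_j\wedge Y_{j+1}\ne0$. Its coefficients are polynomials, so \eqref{eq:chain} implies
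\begin{equation}\label{eq:sum}
d(Y_j)+d(Y_{j+1})\ge p\,d(V_j)+\kappa\qquad(1\le j<m).
\end{equation}

We prove by induction that $d(V_j)=d(h_jY_j)$. This is clear for $j=1$. If it holds for some $j<m$, then $d(V_j)\ge d(Y_j)\ge0$, and \eqref{eq:sum} gives
\[
d(h_{j+1}Y_{j+1})\ge d(Y_{j+1})\ge(p-1)d(V_j)+\kappa>d(V_j).
\]
So it holds for $j+1$. This proves (3), and shows that $0\le d(V_1)<\cdots<d(V_m)$.

By this monotonicity, \eqref{eq:chain} and Lemma~\ref{lem:ultra}, we have $\theta(Y_j,Y_m)\ge p\,d(V_j)+\kappa$ for every $j<m$. Therefore
\[
d(h_jY_j\wedge Y_m)=d(V_j)+d(Y_m)-\theta(Y_j,Y_m)\le d(Y_m)-\kappa.
\]
Since $V_m\wedge Y_m=\sum_{j<m}h_jY_j\wedge Y_m$, assertion (4) follows.
\end{proof}

\begin{corollary}\label{cor:criterion}
Suppose that $V_\varphi=gW$, where $0\ne g\in R$ and $W$ is a derivation of $R$ with $d(W)<\kappa$. If the coefficients of $W$ generate a nonprincipal ideal, then $\varphi$ is wild.
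\end{corollary}

\begin{proof}
Assume that $\varphi$ is tame, and take $Y=Y_m$ from Lemma~\ref{lem:chain}. If $W\wedge Y\ne0$, then
\[
d(V_\varphi\wedge Y)\ge\deg g=d(V_\varphi)-d(W)>d(Y)-\kappa,
\]
contrary to part (4) of that lemma. Hence $W=hY$ with $h\in R$, by \eqref{eq:primitive}. The coefficients of $W$ then generate the principal ideal $hR$, a contradiction.
\end{proof}

\section{The flux of a determinant-dependent row operation}\label{sec:wild}

Take $n=4+r$, and put
\[
R=F[x,y,z,t,s_1,\ldots,s_r],\qquad B=F[z,t,\delta,s_1,\ldots,s_r],\qquad D_0=t\partial_x+z\partial_y.
\]
Here $d(D_0)=1<\kappa$, and the ideal $(z,t)$ is not principal. By Corollary~\ref{cor:criterion},
\begin{equation}\label{eq:test}
V_\varphi=gD_0,\quad 0\ne g\in R\quad\Longrightarrow\quad\varphi\text{ is wild}.
\end{equation}
For $h\in B$, let $\sigma_h=(x+ht,y+hz,z,t,s_1,\ldots,s_r)$ and $h'=\partial h/\partial\delta$. Denote by $C_B$ the operator $C$ of the polynomial ring $B$, formed with its displayed generators.

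\begin{lemma}\label{lem:computation}
We have $V_{\sigma_h}=gD_0$, where
\[
g=\begin{cases}C_B(h)+h'&\text{if }p=2\text{ and }r=0,\\ C_B(h)&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
We first check that every $G\in B$ satisfies
\begin{equation}\label{eq:CB}
C(G)=0,\qquad C(zy^{p-1}G)=zC_B(G),\qquad C(tx^{p-1}G)=tC_B(G).
\end{equation}
After extracting $p$th powers, we may assume that $G=\delta^kM$, where $M$ is a monomial in $z,t,s_1,\ldots,s_r$ and all exponents, including $k$, are at most $p-1$. The first identity holds because $G$ has degree $k<2(p-1)$ in $x,y$. In the second, a term involving $x^{p-1}$ occurs only for $k=p-1$, and that term is $z^p(xy)^{p-1}M$. This gives the second identity. The third follows in the same way from the term $t^p(xy)^{p-1}M$.

The first two components $f_1,f_2$ of $\sigma_h$ satisfy
\[
\delta=zf_1-tf_2,\qquad x=f_1-ht,\qquad y=f_2-hz.
\]
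Hence $D_1y=-z^2h'$ and $D_2x=t^2h'$. Substituting $zf_1=\delta+zth+ty$ and $tf_2=-\delta+zth+zx$, and using \eqref{eq:CB}, we get
\begin{align*}
V_{\sigma_h}(y)&=-C(f_1y^{p-1}z^2h')=z\,C_B(-\delta h'-zthh'),\\
V_{\sigma_h}(x)&=C(f_2x^{p-1}t^2h')=t\,C_B(-\delta h'+zthh').
\end{align*}
The other variables are components of $\sigma_h$, so the flux kills them.

Since $C_B$ kills $(\delta h)'$, we have $C_B(-\delta h')=C_B(h)$. For odd $p$ it also kills $zthh'=(zth^2/2)'$. For $p=2$, Lemma~\ref{lem:cartier}(3), applied in $B$, gives $C_B(zthh')=C_B(zt\delta)h'$. The factor $C_B(zt\delta)$ is $1$ if $r=0$ and $0$ if $r>0$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
In characteristic $2$, Lemma~\ref{lem:computation} with $r=0$ and $h=\delta$ gives
\[
V_f=t\partial_x+z\partial_y.
\]
So $f$ is wild by \eqref{eq:test}. If $2$ is not a unit of $A$, then $A$ has a residue field of characteristic $2$, and a tame factorization over $A$ would reduce to one over that field. If $2$ is a unit, the factorization over $\ZZ[1/2]$ in \cite[Theorem~1]{MS} applies.

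It remains to treat the components. Let $p=2$. Interchanging $x$ with $y$ and $z$ with $t$ reduces us to
\[
w=y+\delta z=y+xz^2+yzt.
\]
We have $\Lambda_{\id}(w)=C(xw\,\partial_xw)=zC(xw)=z$. If $w$ is a component of a tame automorphism $\varphi$, then $\Lambda_\varphi(w)=0$, and so $V_\varphi(w)=z$ by \eqref{eq:difference}.

Apply Lemma~\ref{lem:chain}, and choose the least $j$ with $V_j(w)=z$. Then $j\ge1$, and $Y=Y_j$ satisfies $Yw\ne0$. Let $\chi$ be a tame automorphism with flux $V_j$ such that $Y$ is the partial derivative with respect to a component $q$ of $\chi$. By \eqref{eq:difference}, $\Lambda_\chi(w)=0$. In characteristic $2$ we have $Y^2=0$. Hence, for every $g\in R$,
\begin{align*}
Yw\cdot\Lambda_\chi(g)+Yg\cdot\Lambda_\chi(w)
&=C\bigl(q\cdot Yw\cdot Yg\cdot(g\,Yw+w\,Yg)\bigr)\\
&=C\bigl(q\cdot Y(wg\cdot Yw\cdot Yg)\bigr)
=C(wg\cdot Yw\cdot Yg).
\end{align*}
The last equality uses $Yq=1$ and Lemma~\ref{lem:cartier}(2). Taking $g=x_k$ gives
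\[
Yw\cdot V_j(x_k)=C(wx_k\cdot Yw\cdot Yx_k).
\]
Since $\deg(wx_k)=4=n$, Lemmas~\ref{lem:cartier}(1) and~\ref{lem:chain}(3) imply
\[
\deg Yw+2d(V_j)\le d(Y)\le d(V_j).
\]
All three degrees are nonnegative, so they are zero. Thus $Y$ has constant coefficients and $Yw$ is a nonzero constant. But the derivatives of $w$ with respect to $x,y,z,t$ are
\[
z^2,\qquad 1+zt,\qquad yt,\qquad yz,
\]
and their $F$-linear span contains no nonzero constant. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}, parts \textup{(1)} and \textup{(4)}]
By \eqref{eq:test}, it suffices to show that $g\ne0$ in Lemma~\ref{lem:computation}. If $(p,r)\ne(2,0)$, then $g=C_B(h)$. This is nonzero exactly when some monomial of $h$ has exponent congruent to $-1$ in every generator of $B$.

If $(p,r)=(2,0)$, each of the hypotheses implies $h'\ne0$. In $B$ we have $C_B(h)^2=\partial_z\partial_th'$. The degree of this polynomial in $z,t,\delta$ is less than that of $h'$, so $C_B(h)\ne h'$ and $g\neq0$.
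\end{proof}

\section{The tame members of the family}\label{sec:tame}

In this section $F$ is any field of characteristic $p\ne2$. In $F[x,v,z,u]$, fix $P\in F[v]$ and $Q\in F[u]$, and put
\[
q=zx+P(v),\qquad w=q+Q(u).
\]
For $h\in F[z,u,q]$, let $T_h$ fix $z,u$ and act by
\[
v\longmapsto v+zh,\qquad x\longmapsto x-\frac{P(v+zh)-P(v)}z.
\]
It fixes $q$ and $w$, and $T_hT_k=T_{h+k}$. Interchanging the roles of $(v,P)$ and $(u,Q)$ defines maps $U_h$, which fix $z,v,w$ and send $u$ to $u+zh$. Let $\Sigma$ be the additive group of all $h$ for which $T_h$ is tame over $F[z]$. The following is a form of Smith's argument \cite{Smith}; its symmetric version applies to $U_h$.

\begin{lemma}\label{lem:smith}
The group $\Sigma$ is stable under the substitutions
\[
u\mapsto u+g\quad(g\in F[z,q]),\qquad q\mapsto q+zg\quad(g\in F[z,u]).
\]
It contains $F[z,u]$ and $F[z,q]$, as well as $cw$, $cuw$ and $czw^2$ for all $c\in F[z]$.
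\end{lemma}

\begin{proof}
The substitutions are induced by the elementary maps $\chi=E_u(g)$ and $\chi=E_x(g)$. Both fix $v,z$ and preserve $F[z,u,q]$, so $\chi T_h\chi^{-1}=T_{\chi(h)}$. For $h\in F[z,u]$, the map $T_h$ is triangular.

Applying the first substitution to $u$ and then to $u^2$ shows that $\Sigma$ contains $F[z,q]$ and $uF[z,q]$. Applying the second to $q^2$ shows that it contains $zqF[z,u]$. The last assertion follows on expanding $w=q+Q(u)$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:family}]
The wildness assertions in (2) and (3) follow from (1). Let $S$ be the additive group of all $h\in F[z,t,\delta]$ with $\sigma_h$ tame. It contains $F[z,t]$. Each of the tame maps
\[
\chi=(y,x,t,z),\qquad \chi=E_y(-\lambda t^{j-1}),\qquad \chi=(x,\ y+\lambda xt^{j-1},\ z+\lambda t^j,\ t),
\]
with $\lambda\in F$ and $j\ge1$, satisfies $\chi\sigma_h\chi^{-1}=\sigma_{\chi(h)}$. Thus $S$ is stable under the corresponding substitutions
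\begin{equation}\label{eq:substitutions}
(z,t,\delta)\mapsto(t,z,-\delta),\qquad\delta\mapsto\delta+\lambda t^j,\qquad z\mapsto z+\lambda t^j.
\end{equation}
Following \cite{MS}, put $y=v+u$ and $t=v-u$. With $P=-v^2$ and $Q=u^2$ we have $w=\delta$, and
\begin{equation}\label{eq:split}
\sigma_h=T_{h/2}U_{h/2}\qquad(h\in F[z,\delta]).
\end{equation}
Indeed, both sides fix $z,\delta$ and add $zh/2$ to each of $u,v$.

(2) By Lemma~\ref{lem:smith} and \eqref{eq:split}, $S$ contains $c\delta$ and $cz\delta^2$ for $c\in F[z]$. By \eqref{eq:substitutions}, it contains $F[t]\delta$ and
\[
cz(\delta+t^j)^2-cz\delta^2-czt^{2j}=2czt^j\delta\qquad(j\ge1).
\]
These elements generate $F[z,t]\delta$ additively.

(3) The field $F$ is infinite. If an $F$-subspace contains all values of a polynomial in $\lambda\in F$, it therefore contains its coefficients. We apply this to the largest $F$-subspaces of $\Sigma$ and $S$. For $c\in F[z]$, take the coefficient of $\lambda$ in
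\[
c(u+\lambda q^l)^{j+1}\qquad\text{and}\qquad c(q+\lambda zu^j)^{l+1}.
\]
We obtain $cu^jq^l\in\Sigma$ if $j+1\ne0$ in $F$, and $czu^jq^l\in\Sigma$ if $l+1\ne0$ in $F$. For $p=0$, this and \eqref{eq:split} give $F[z,\delta]\subseteq S$.

For odd $p$, expand
\[
\delta^k=\sum_l\binom kl u^{2(k-l)}q^l.
\]
If both exponents in a term are congruent to $-1$, then $l\equiv-1$ and $k\not\equiv-1\pmod p$. Its binomial coefficient then vanishes by Lucas's theorem. So $cz\delta^k\in\Sigma$. The same argument applies to $U_h$, and \eqref{eq:split} gives $zF[z,\delta]\subseteq S$.

In either case $tF[t,\delta]\subseteq S$ by symmetry. For $i,j\ge1$ and $k\geq0$, use \eqref{eq:substitutions} and take the coefficient of $\lambda$ in
\[
z^i(\delta+\lambda t^j)^{k+1},\qquad (z+\lambda t^j)^{i+1}\delta^k,\qquad (t+\lambda z^i)^{j+1}\delta^k.
\]
It follows that $Fz^it^j\delta^k\subseteq S$ unless $i+1$, $j+1$ and $k+1$ all vanish in $F$. We have now obtained every monomial when $p=0$, and every noncritical monomial in $(z,t)$ when $p$ is odd.
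\end{proof}

\section{The Freudenburg--Moser-Jauslin involution}\label{sec:fmj}

Consider the automorphism
\[
\psi=\bigl(a,\ b,\ (1-ab)x+a^3y,\ -b^3x+(1+ab+a^2b^2)y\bigr)
\]
of $F[a,b,x,y]$. The involution of \cite{FMJ} is $\tau=\psi\iota$, where $\iota=(b,a,y,x)$. By \cite[Theorem~2]{MS}, $\psi$ is tame over $F[b]$ whenever $6\ne0$ in $F$.

\begin{theorem}\label{thm:fmj}
Let $F$ be a field. The automorphism $\psi$ is tame over $F[b]$ if and only if the characteristic of $F$ is not $2$. In particular, $\tau$ is tame in characteristic $3$.
\end{theorem}

For $h\in F[v,u]$ and $\lambda\in F$, let $N_{h,\lambda}$ be the automorphism of $F[x,v,b,u]$ that fixes $b$, $u$ and $bx+h$, and sends $v$ to $v+\lambda b(bx+h)$. We use the reduction in \cite[Sections~6.1--6.3]{MS}, whose identities have coefficients in $\ZZ[1/2]$. It expresses $\psi$ as a product of maps tame over $F[b]$ and, up to interchanging $u$ and $v$, four maps $N_{h,\pm1/2}$, with $h$ equal to
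\begin{equation}\label{eq:potentials}
vu^2-v^3-2uv-u^3,\qquad (v-u^2/2)u^2-(v-u^2/2)^3,\qquad 2uv-u^3,\qquad 0.
\end{equation}
Division by $3$ enters \cite{MS} only afterwards, when a binary cubic is written as a sum of cubes. We complete a square instead.

\begin{lemma}\label{lem:three}
Let $F$ have characteristic $3$, and let $h=c(u)v+\beta v^3+k(u)$, where $\beta\in F$, $c,k\in F[u]$ and $\deg c\le2$. Then $N_{h,\lambda}$ is tame over $F[b]$ for every $\lambda\in F$.
\end{lemma}

\begin{proof}
For $\gamma\in F$, put $r=v+\gamma u$ and $m=r+c(u)$. Let $X_\gamma$ fix $b$, $m$ and $bx+h$, and send $u$ to $u+\lambda b(bx+h)$. Since it changes $h$ by a multiple of $b$, this defines a polynomial map; its inverse is obtained by negating $\lambda$. We have
\[
X_0(u)=X_1(u),\qquad X_0(v)=X_1(v)+\lambda b(bx+h).
\]
Thus $N_{h,\lambda}=X_1^{-1}X_0$, and it suffices to factor $X_\gamma$.

In characteristic $3$ we have $v^3=r^3-\gamma^3u^3$. Therefore
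\[
h=\tfrac12m^2+P(r)+Q(u),\qquad P(r)=\beta r^3-\tfrac12r^2,
\]
for some $Q\in F[u]$. Put $w=bx+P(r)+Q(u)$. Then $X_\gamma$ is the product of two maps fixing $b,m,w$, which add $\lambda bm^2/2$ and $\lambda bw$, respectively, to $u$. The first is triangular in the tame coordinates $(m,u,x)$ over $F[b]$.

The second sends $r=m-c(u)$ to $r+bg$, where
\[
g=-\lambda c'(u)w-c_2\lambda^2bw^2
\]
and $c_2$ is the coefficient of $u^2$ in $c$. In the notation of Section~\ref{sec:tame}, with $(r,b)$ in place of $(v,z)$, this map is $T_gU_{\lambda w}$. Since $\deg c'\le1$, both factors are tame over $F[b]$ by Lemma~\ref{lem:smith}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:fmj}]
In characteristic $3$, each polynomial in \eqref{eq:potentials} has the form required by Lemma~\ref{lem:three}. Hence $\psi$ is tame over $F[b]$, and $\tau$ is tame.

Now let $F$ be perfect of characteristic $2$, and suppose that $\psi$ is tame over $F[b]$. Regard its factors as point maps in $X=(a,x,y)$ over $F[b]$. Since $\psi$ fixes the origin, we can arrange that every factor does. Indeed, if $P_j$ is the image of the origin after $j$ factors, replace the $j$th factor $e_j$ by $X\mapsto e_j(X+P_{j-1})-P_j$.

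For an elementary or linear map $e$ fixing the origin, $b^{-1}e(bX)$ is again elementary or linear over $F[b]$. Hence $b^{-1}\psi(bX)$ is tame. Renaming $a,b$ as $t,z$, this map fixes $z,t$ and acts on the column $(x,y)^{\mathsf T}$ by
\[
\begin{pmatrix}\alpha&\beta\\ \gamma&\eta\end{pmatrix}
=\begin{pmatrix}1+tz^2&t^3z^3\\ z^3&1+tz^2+t^2z^4\end{pmatrix}.
\]
Let $\varphi$ be its inverse, a tame automorphism of $F[x,y,z,t]$. Then $f_1=\eta x+\beta y$, $D_1x=\alpha$ and $D_1y=\gamma$. Consequently
\[
V_\varphi(x)=C(\alpha\beta xy)=tz,\qquad V_\varphi(y)=C(\gamma\eta xy)=z^2,\qquad V_\varphi(z)=V_\varphi(t)=0.
\]
Thus $V_\varphi=zD_0$, which contradicts \eqref{eq:test}. The case of an imperfect field follows by extension of scalars.
\end{proof}

\section{Use of AI}

The arguments and the text of this paper were produced by an AI system. The calculations were not checked with computer algebra.

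\begin{thebibliography}{99}

\bibitem{BS}
S.~Bara\'nczuk and T.~\'Slusarski, \emph{Iterated Cartier flux and non-finite generation of tame polynomial automorphism groups over finite fields}, arXiv:2608.24638 (2026).

\bibitem{Cartier}
P.~Cartier, \emph{Une nouvelle op\'eration sur les formes diff\'erentielles}, C. R. Acad. Sci. Paris \textbf{244} (1957), 426--428.

\bibitem{Cohn}
P.~M.~Cohn, \emph{On the structure of the $GL_2$ of a ring}, Publ. Math. IH\'ES \textbf{30} (1966), 5--53.

\bibitem{FMJ}
G.~Freudenburg and L.~Moser-Jauslin, \emph{A nonlinearizable action of $S_3$ on $\mathbb C^4$}, Ann. Inst. Fourier \textbf{52} (2002), 133--143.

\bibitem{Jung}
H.~W.~E.~Jung, \emph{\"Uber ganze birationale Transformationen der Ebene}, J. Reine Angew. Math. \textbf{184} (1942), 161--174.

\bibitem{vdKulk}
W.~van der Kulk, \emph{On polynomial rings in two variables}, Nieuw Arch. Wisk. (3) \textbf{1} (1953), 33--41.

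\bibitem{Kuroda}
S.~Kuroda, \emph{Nagata's conjecture on a polynomial automorphism in positive characteristic}, arXiv:2609.14611 (2026).

\bibitem{MW}
S.~Maubach and R.~Willems, \emph{Polynomial automorphisms over finite fields: Mimicking non-tame and tame maps by the Derksen group}, arXiv:0912.3387 (2009).

\bibitem{MS}
A.~Miasnikov and I.~Shestakov, \emph{Tameness of the Anick automorphism and the Freudenburg--Moser-Jauslin involution}, arXiv preprint, October 2026.

\bibitem{SU}
I.~P.~Shestakov and U.~U.~Umirbaev, \emph{The tame and the wild automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc. \textbf{17} (2004), 197--227.

\bibitem{Smith}
M.~K.~Smith, \emph{Stably tame automorphisms}, J. Pure Appl. Algebra \textbf{58} (1989), 209--212.

\end{thebibliography}

\end{document}
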